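\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dist}{\operatorname{dist}}

\title[Higher order and fractional Schr\"odinger equations]{Pointwise convergence for higher order and fractional Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Carleson's convergence problem for the flow $e^{itP(D)}$ on $\R^n$. When $P$ is a real polynomial of degree $k$ with nonsingular leading form, we prove that the critical Sobolev exponent equals $1/2$ if $k$ is odd and $n\ge 2k$, and that for every $k\ge2$ it tends to $1/2$ as $n\to\infty$. For the fractional symbols $|\xi|^a$, $a>1$, we prove that convergence fails in $H^{1/4}(\R^n)$ for all $n\ge2$, that the critical exponent is larger than $1/4$ for all $n\ge3$, and that
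\[ s\ge \frac13-\frac1{6(n-1)} \]
is necessary for $n\ge4$.
\end{abstract}

\maketitle

\section{Introduction}

Given a real symbol $P$ on $\R^n$, let
\[
e^{itP(D)}f(x)=\frac1{(2\pi)^n}\int_{\R^n}e^{i(x\cdot\xi+tP(\xi))}\,\widehat f(\xi)\,d\xi .
\]
We are interested in the critical exponent $s_c(P)$, the infimum of those $s$ for which $e^{itP(D)}f\to f$ almost everywhere as $t\to0$ for all $f\in H^s(\R^n)$. For $P(\xi)=|\xi|^2$ one has $s_c=\frac{n}{2(n+1)}$. This is due to Carleson \cite{Carleson} and Dahlberg and Kenig \cite{DK} when $n=1$. In higher dimensions the lower bound is Bourgain's \cite{Bourgain2016}, and the upper bound was proved by Du, Guth and Li \cite{DGL} and by Du and Zhang \cite{DZ}. For nondegenerate indefinite quadratic forms, Rogers, Vargas and Vega \cite{RVV} found that $s_c=1/2$; see Chu \cite{Chu} for recent counterexamples for generalizations of that case.

For polynomials of degree $k\ge3$ the gap is wide. It is known that $s_c(P)\le1/2$ whenever the gradient of the leading form does not vanish on $\R^n\setminus\{0\}$; see \cite{BD,RVV}. In the other direction, An, Chu and Pierce \cite{ACP} proved that
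\begin{equation}\label{ACPbound}
s_c(\xi_1^k+\dots+\xi_n^k)\ge\frac14+\frac{n-1}{4((k-1)n+1)} .
\end{equation}
Their method was extended by Eceizabarrena and Ponce-Vanegas \cite{EP} and by Chu and Pierce \cite{CP} to other nonsingular forms with rational coefficients whose variables are partly separated. The exponents in these three works stay below $\frac14+\frac1{4(k-1)}$ in all dimensions, which leaves open whether $1/2$ can be lowered for such symbols by an amount depending only on the degree.

Even less is known for the fractional symbols $|\xi|^a$ with $a>1$, $a\neq2$. Sj\"olin \cite{Sjolin} proved that convergence holds in $H^{1/4}(\R)$ and that $1/4$ is optimal. In higher dimensions the bound $s_c\le1/2$ of \cite{Sjolin,Vega} was improved to $s_c\le\frac n{2(n+1)}$ by Cho and Ko \cite{CK}. To our knowledge, however, no necessary condition beyond $s\ge1/4$ was available in any dimension, even for $|\xi|^4$. In particular, it was not known whether Sj\"olin's theorem holds for $n\ge2$.

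We answer both questions in the negative. Let us say that \emph{convergence fails in $H^s$} if there are $f\in H^s(\R^n)$ and positive times $t_j\to0$ such that
\[
\limsup_{j\to\infty}|e^{it_jP(D)}f(x)|=\infty
\]
on a set of positive measure. A form is \emph{nonsingular} if its gradient has no zero in $\C^n\setminus\{0\}$, as is the case for a generic form.

\begin{theorem}\label{ThmPoly}
Let $P$ be a real polynomial on $\R^n$ of degree $k\ge2$ with nonsingular leading form.
\begin{enumerate}
\item[(i)] If $k$ is odd and $n\ge2k$, convergence fails in $H^s$ for all $s<1/2$. Hence $s_c(P)=1/2$.
\item[(ii)] If $m\ge1$ is an integer with $\binom{m+k}{k}\le n+1$, convergence fails in $H^s$ for
\[ s<\frac12-\frac{k}{2(m+k)} . \]
\item[(iii)] If $P(\xi)=\xi_1^k+\dots+\xi_n^k$ and $m=\big\lfloor\frac{n-1}{\lceil k/2\rceil}\big\rfloor\ge1$, convergence fails in $H^s$ for
\[ s<\frac12-\frac{k}{4(m+k)} . \]
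\end{enumerate}
\end{theorem}

\begin{remark}
Since $\binom{m+k}{k}\le(m+1)^k$, when $n\ge2^k$ we may take $m=\lfloor n^{1/k}\rfloor-1$ in (ii) and obtain $s_c(P)\ge\frac12-\frac k2n^{-1/k}$. No arithmetic condition is imposed on the coefficients of $P$. For $k=2$, part (iii) gives Bourgain's exponent. For $k=4$ and odd $n$ it gives $\frac12-\frac2{n+7}$, whereas the right hand side of \eqref{ACPbound} is less than $1/3$.
\end{remark}

The form $|\xi|^4$ is singular for $n\ge2$, so it is not covered by Theorem~\ref{ThmPoly}. Our second result uses no algebraic structure and applies to the following class.

\begin{definition}\label{DefSymbol}
A continuous $P:\R^n\to\R$ is a \emph{nondegenerate symbol of order $a>1$} if it is $C^3$ away from the origin and, as $R\to\infty$, the functions $R^{-a}P(R\,\cdot)$ converge in $C^3_{\rm loc}(\R^n\setminus\{0\})$ to a function whose Hessian is invertible at some point.
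\end{definition}

\begin{theorem}\label{ThmFrac}
Let $P(\xi)=|\xi|^a$ with $a>1$, or more generally let $P$ be a nondegenerate symbol of order $a>1$.
\begin{enumerate}
\item[(i)] If $n\ge2$, convergence fails in $H^{1/4}$.
\item[(ii)] If $n=3$, convergence fails in $H^s$ for $s<\frac14+\varepsilon_0$, where $\varepsilon_0>0$ is an absolute constant.
\item[(iii)] If $n\ge4$, convergence fails in $H^s$ for $s<\frac13-\frac1{6(n-1)}$.
\item[(iv)] If $n\ge3$ and $P(\xi)=|\xi|^a$ with $1<a<2$, convergence fails in $H^s$ for $s<\frac13-\frac1{6n}$.
\end{enumerate}
\end{theorem}

Together with the upper bounds recalled above, the two theorems give
\[
\begin{array}{ll}
s_c=\frac12, & \text{nonsingular, $k$ odd, } n\ge2k,\\[5pt]
s_c\in\big[\frac12-\frac k2n^{-1/k},\,\frac12\big], & \text{nonsingular, $k$ even, } n\ge2^k,\\[5pt]
s_c\in\big[\frac13-\frac1{6n},\,\frac n{2(n+1)}\big], & |\xi|^a,\ 1<a<2,\ n\ge3,\\[5pt]
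s_c\in\big[\frac13-\frac1{6(n-1)},\,\frac n{2(n+1)}\big],\quad & |\xi|^a,\ a>2,\ n\ge4 .
\end{array}
\]
We do not determine $s_c$ in the last three cases, and we do not decide whether $s_c(|\xi|^a)>1/4$ for all $a>1$ when $n=2$.

Our construction resembles the mechanism used by Eceizabarrena and Luc\`a \cite{EL}, after Moyua and Vega \cite{MV}, for the periodic Schr\"odinger equation. Their datum is built from Dirichlet kernels. Since the symbol takes integer values on the frequency lattice, the solution becomes large again at rational times, which is the Talbot effect. On $\R^n$ we are free to choose the lattice, and we look for one on which the symbol is
\begin{equation}\label{NormalForm}
\text{constant}+\theta\cdot y+q(y),\qquad y\in K^{-1}\{1,\dots,K\}^m,
\end{equation}
with $q$ a rational polynomial and $\theta$ a badly approximable vector. The term $q$ makes the Dirichlet kernel reappear periodically, and the drift $\theta$ makes its peaks sweep all of space.

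Such a drift was used for $|\xi|^2$ by Bourgain \cite{Bourgain2013} and by Luc\`a and Rogers \cite{LR2017,LR2019}, and there it comes from Galilean invariance. Other symbols have no such invariance, and our main task is to replace it. In Theorem~\ref{ThmPoly} we show that the restrictions of $P$ to affine subspaces fill an open set of polynomials, so that $q$ and $\theta$ can be prescribed independently. In odd degree we can even take $q=0$, and we are then in the situation of \cite{RVV}. In Theorem~\ref{ThmFrac} we work at frequency $R$ in a region where the cubic Taylor terms are negligible. We use lattice points on spheres, as in \cite{Bourgain2013}, together with a Dahlberg--Kenig wave packet in one further direction, as in \cite{Bourgain2016}. When $n=3$ the sphere is a circle, and we replace its lattice points by the algebraic numbers from the recent disproof of the unit distance conjecture \cite{OpenAI,Remarks}.

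The article is organized as follows. Section~\ref{SecPrelim} reduces both theorems to the construction of suitable finite sets of frequencies. Theorem~\ref{ThmPoly} is proved in Section~\ref{SecPoly} and Theorem~\ref{ThmFrac} in Sections~\ref{SecFrac} and~\ref{SecCircle}. In Appendix~\ref{App} we pass from lower bounds for the maximal function to a divergent solution.

\section{Preliminaries}\label{SecPrelim}

Throughout, $a$ is the order of $P$, so $a=k$ for a polynomial, and
\[
P_R(\xi)=R^{-a}P(R\xi),\qquad P_\infty=\lim_{R\to\infty}P_R .
\]
The function $P_\infty$ is homogeneous of degree $a$. For a finite subset $A$ of an abelian group $G$ we write $pA=A+\dots+A$, with $p$ summands. A map $E:G\to\R$ is \emph{$\delta$-separated} on a set if its values at any two distinct points of the set differ by at least $\delta$.

The first lemma is the form of the Talbot effect that we need. An exponential sum over a set with few $p$-fold sums returns to nearly its maximal size in every long enough time interval.

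\begin{lemma}\label{LemReturn}
Let $A\subset G$ be finite, let $\varphi,E:G\to\R$ be homomorphisms, and assume that $E$ is $\delta$-separated on $pA$. Then every closed interval $I$ of length at least $4\pi/\delta$ contains a time $t$ with
\[
\Big|\sum_{\kappa\in A}e^{i(\varphi(\kappa)+tE(\kappa))}\Big|\ge\frac{\#A}{2\,(\#pA)^{1/(2p)}} .
\]
\end{lemma}

\begin{proof}
Call the sum $S(t)$. Then $S(t)^p=\sum_{z\in pA}r(z)e^{i\varphi(z)}e^{itE(z)}$, where $r(z)$ counts the representations of $z$ as an ordered sum of $p$ elements of $A$. The inequality of Montgomery and Vaughan \cite{MontV} states that
\[
\int_I\Big|\sum_j c_je^{it\lambda_j}\Big|^2dt\ge\Big(|I|-\frac{2\pi}\delta\Big)\sum_j|c_j|^2
\]
if the real numbers $\lambda_j$ are at least $\delta$ apart. By this and the Cauchy--Schwarz inequality,
\[
\frac1{|I|}\int_I|S|^{2p}\ge\frac12\sum_z r(z)^2\ge\frac{(\#A)^{2p}}{2\,\#pA}. \qedhere
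\]
\end{proof}

The next two lemmas provide the drift. Let $q\in\Q[y_1,\dots,y_m]$ have degree at most $k$, where $k\ge2$, and let $\nu\in\N$ be a common denominator of its coefficients. For $K\in\N$ and $\theta\in\R^m$ define
\begin{equation}\label{DefAK}
\begin{split}
A_K&=\big\{\big(z,\nu K^kq(z/K)\big):z\in\{1,\dots,K\}^m\big\}\subset\Z^{m}\times\Z,\\
E_\theta(z,j)&=\frac{\theta\cdot z}K+\frac j{\nu K^k}.
\end{split}
\end{equation}
On $A_K$, the homomorphism $E_\theta$ takes the values $\theta\cdot y+q(y)$ with $y=z/K$, as in \eqref{NormalForm}.

\begin{lemma}\label{LemDrift}
Let $Q\subset\R^m$ be a cube and $p\in\N$. For all large $K$ we have $\#pA_K\lesssim K^{m+k}$, and there is $\theta\in Q$ such that $E_\theta$ is $cK^{-m-k}$-separated on $pA_K$. The constants do not depend on $K$.
\end{lemma}

\begin{proof}
The points $(z,j)\in pA_K$ satisfy $z\in\{1,\dots,pK\}^m$ and $|j|\lesssim K^k$, which gives the first claim. For the second, let $M=\nu K^{k-1}$, so that $\nu K^kE_\theta(z,j)=M\theta\cdot z+j$. If $z\in\Z^m$ has $z_i\ne0$ and $K$ is large, then $M\theta\cdot z$ runs over an interval of length at least one as $\theta_i$ runs over a side of $Q$. Hence the proportion of $\theta\in Q$ with $\dist(M\theta\cdot z,\Z)<\eta$ is at most $4\eta$. Taking $\eta=\frac18(2pK+1)^{-m}$, we find $\theta\in Q$ with $\dist(M\theta\cdot z,\Z)\ge\eta$ whenever $0<|z|_\infty\le pK$. Thus $|M\theta\cdot z+j|\ge\eta$ for every nonzero $(z,j)\in pA_K-pA_K$, the case $z=0$ being trivial.
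\end{proof}

\begin{lemma}\label{LemDirection}
Let $m\ge2$ and let $Z\subset\R^m\setminus\{0\}$ be finite. There is a unit vector $\omega$ such that
\[
\min_{z\in Z}|\omega\cdot z|\ge c_m\Big(\sum_{z\in Z}|z|^{-1}\Big)^{-1}.
\]
\end{lemma}

\begin{proof}
The set of $\omega\in S^{m-1}$ with $|\omega\cdot z|<\eta$ has measure $O(\eta/|z|)$. For the value of $\eta$ in the statement, with $c_m$ small, these sets do not cover the sphere.
\end{proof}

We now turn sets of frequencies into solutions. Fix a ball $B\subset\R^n$ and $C_0\ge1$ such that, for all large $R$, the gradient and the Hessian of $P_R$ are bounded by $C_0$ on the concentric ball $2B$.

\begin{proposition}\label{PropMain}
There is $c_0>0$ such that the following holds for large $R$. Let $A\subset G$ be finite, $p\in\N$ and $0<\sigma\le(\#pA)^{-1/(2p)}$. Let $L:G\to\R^n$ and $E:G\to\R$ be homomorphisms, and let $\xi_*\in\R^n$, $E_*\in\R$. Assume that the points $\xi_\kappa=\xi_*+L(\kappa)$ lie in $B$ and satisfy
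\begin{equation}\label{Resonance}
|P_R(\xi_\kappa)-E_*-E(\kappa)|\le c_0\,\sigma R^{-1},\qquad \kappa\in A .
\end{equation}
\begin{enumerate}
\item[(a)] If $E$ is $4\pi R^{-1}$-separated on $pA$, set $\Lambda=\sigma^{1+n/2}(\#A)^{1/2}$.
\item[(b)] If $E$ is $4\pi R^{-1/2}$-separated on $pA$, and there are a unit vector $w$ and a real number $b$ with $|b|\ge1/C_0$ such that
\begin{equation}\label{Speed}
|\partial_wP_R(\xi_\kappa)-b|\le R^{-1/2},\qquad\kappa\in A,
\end{equation}
set $\Lambda=R^{1/4}\sigma^{1+n/2}(\#A)^{1/2}$.
\end{enumerate}
In either case there is $f\ne0$, with $\widehat f$ bounded and supported in $|\xi|\lesssim R$, such that
\begin{equation}\label{LowerBound}
\sup_{0<t\le2C_0R^{1-a}}|e^{itP(D)}f(x)|\gtrsim\Lambda\,\|f\|_2
\end{equation}
on a subset of $B(0,1)$ of measure $\gtrsim1$. Here $c_0$ and the implicit constants depend only on $n$, $B$ and $C_0$.
\end{proposition}

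\begin{proof}
In case (a) define
\[
\Omega=B(0,c_0\sigma R^{-1}),\qquad X=B(0,R),\qquad I_x=[R,2R].
\]
In case (b) put $t_x=-x\cdot w/b$ and define
\begin{gather*}
\Omega=\{\rho w+\zeta:\ |\rho|\le c_0\sigma R^{-1/2},\ |\zeta|\le c_0\sigma R^{-1}\},\\
X=\{x\in B(0,R):t_x>0\},\qquad I_x=[t_x,t_x+R^{1/2}].
\end{gather*}
In both cases $I_x\subset(0,2C_0R]$ for $x\in X$. The sets $\xi_\kappa+\Omega$ are pairwise disjoint. Indeed, if two of them meet, then \eqref{Resonance} gives $|E(\kappa)-E(\kappa')|\le C_0\operatorname{diam}\Omega+2c_0R^{-1}$. For small $c_0$ this contradicts the separation of $E$, since $pA$ contains a translate of $A$.

Let $\widehat g=\sum_{\kappa\in A}\mathbf 1_{\xi_\kappa+\Omega}$, so that $\|g\|_2\simeq(\#A\,|\Omega|)^{1/2}$. We claim that for $x\in X$, $t\in I_x$ and $\xi\in\xi_\kappa+\Omega$,
\begin{equation}\label{Phase}
x\cdot\xi+tP_R(\xi)=x\cdot\xi_*+tE_*+x\cdot L(\kappa)+tE(\kappa)+O(c_0\sigma).
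\end{equation}
In case (a) this follows from \eqref{Resonance} and $|x|+t\lesssim R$. In case (b), write $\xi=\xi_\kappa+\rho w+\zeta$. By Taylor's formula and \eqref{Speed},
\[
P_R(\xi)=P_R(\xi_\kappa)+\rho b+O(c_0\sigma R^{-1}),
\]
so the only new term in the phase is $\rho(x\cdot w+tb)=\rho b(t-t_x)=O(c_0\sigma)$.

Fix $x\in X$ and apply Lemma~\ref{LemReturn} with $\varphi(\kappa)=x\cdot L(\kappa)$ and $I=I_x$. At the resulting time $t$, \eqref{Phase} gives
\[
(2\pi)^n|e^{itP_R(D)}g(x)|\ge|\Omega|\,\#A\,\Big(\frac\sigma2-Cc_0\sigma\Big)\ge\frac\sigma4\,|\Omega|\,\#A
\]
if $c_0$ is small. Finally let $f(x)=g(Rx)$. Then $\|f\|_2=R^{-n/2}\|g\|_2$ and
\[
e^{itP(D)}f(x)=\big(e^{iR^atP_R(D)}g\big)(Rx).
\]
Thus on $R^{-1}X$ the left hand side of \eqref{LowerBound} is $\gtrsim\sigma(R^n|\Omega|\,\#A)^{1/2}\|f\|_2$. It remains to note that $R^n|\Omega|\simeq\sigma^n$ in case (a) and $R^n|\Omega|\simeq\sigma^nR^{1/2}$ in case (b).
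\end{proof}

For $s\ge0$ the function in the proposition satisfies $\|f\|_{H^s}\lesssim R^s\|f\|_2$, and $R^{1-a}\to0$. Hence, by Lemma~\ref{LemGlue},
\begin{equation}\label{Criterion}
\text{convergence fails in $H^s$ if $\Lambda R^{-s}\to\infty$ along a sequence $R\to\infty$.}
\end{equation}
Unless otherwise stated, we fix a small $\varepsilon>0$ and use the proposition with
\begin{equation}\label{Default}
p=\lceil1/\varepsilon\rceil,\qquad\sigma=R^{-\varepsilon}.
\end{equation}
This choice is allowed whenever $\#pA\le R$, which will hold for large $R$ each time we make it.

\section{Proof of Theorem \ref{ThmPoly}}\label{SecPoly}

Here $P_\infty$ is the leading form of $P$, and $B$ can be any large ball. Let $\mathcal P$ be the space of real polynomials of degree at most $k$ in $y=(y_1,\dots,y_m)$, modulo constants. Its dimension is $N=\binom{m+k}k-1$. For $R\in[1,\infty]$ define
\[
\Phi_R:(\R^n)^{m+1}\to\mathcal P,\qquad\Phi_R(h_0,\dots,h_m)=P_R(h_0+y_1h_1+\dots+y_mh_m).
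\]
These are polynomial maps, $\Phi_\infty$ is homogeneous of degree $k$, and $\Phi_R\to\Phi_\infty$ in $C^1_{\rm loc}$. We will use the following standard consequence of the inverse function theorem: if the differential of $\Phi_\infty$ is onto at a real point $\mathbf h$, then there are a bounded set $\mathcal O$ and a neighborhood $V$ of $\Phi_\infty(\mathbf h)$ such that
\begin{equation}\label{Stable}
V\subset\Phi_R(\mathcal O)\qquad\text{for all large }R .
\end{equation}

To find such points we count dimensions in the manner of Birch \cite{Birch}. Statements of this kind on linear sections of hypersurfaces are known in algebraic geometry; compare \cite{HMP,KZ}. We include the short proof.

\begin{lemma}\label{LemCritical}
Let $Z\subset(\C^n)^{m+1}$ be the set where the differential of the complexification of $\Phi_\infty$ is not onto. Then $Z$ is an algebraic cone with $\dim Z\le nm+N-1$.
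\end{lemma}

\begin{proof}
The set $Z$ is defined by the vanishing of homogeneous minors, so it is an algebraic cone. It is the union, over the nonzero linear functionals $\lambda$ on $\mathcal P\otimes\C$, of the cones
\[
Z_\lambda=\{\mathbf h:\nabla(\lambda\circ\Phi_\infty)(\mathbf h)=0\}.
\]
Fix $\lambda$. The $k$-th powers of affine functions span $\mathcal P$, so there is $\ell(y)=\ell_0+\ell_1y_1+\dots+\ell_my_m$ with $\lambda(\ell^k)\neq0$. On the $n$-dimensional subspace of the points $(\ell_0\xi,\dots,\ell_m\xi)$, $\xi\in\C^n$, we have
\[
\lambda\circ\Phi_\infty(\ell_0\xi,\dots,\ell_m\xi)=\lambda(\ell^k)\,P_\infty(\xi).
\]
Since $P_\infty$ is nonsingular, $Z_\lambda$ meets this subspace only at the origin. By the projective dimension theorem, $\dim Z_\lambda\le n(m+1)-n=nm$. Therefore the variety of pairs $(\mathbf h,[\lambda])$ with $[\lambda]\in\mathbb P^{N-1}$ and $\mathbf h\in Z_\lambda$ has dimension at most $nm+N-1$, and so does its projection $Z$.
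\end{proof}

\subsection*{Proof of (i)}
Take $m=1$, so that $N=k$ and $\dim Z\le n+k-1$. Since $n\ge2k$, we have $\dim Z+k+1\le2n$. Hence the subspaces of $\C^{2n}$ of dimension $k+1$ that meet $Z$ only at the origin form a nonempty Zariski open subset of the Grassmannian. Real subspaces are Zariski dense, so there is a subspace of $\R^{2n}$ of dimension $k+1$ whose unit sphere avoids $Z$.

As $k$ is odd, $\Phi_\infty$ is an odd map from this $k$-dimensional sphere to $\mathcal P\simeq\R^k$. By the Borsuk--Ulam theorem it vanishes at some point $\mathbf h$, and $\mathbf h\notin Z$. The set $V$ in \eqref{Stable} then contains the polynomial $\vartheta y$ for some fixed $\vartheta>0$. Thus, for all large $R$, there are bounded $h_0,h_1\in\R^n$ with
\[
P_R(h_0+yh_1)=P_R(h_0)+\vartheta y,\qquad y\in\R .
\]
Let $K=\lfloor R^{1-\varepsilon}\rfloor$ and $A=\{1,\dots,K\}\subset\Z$, and take $\xi_*=h_0$, $L(z)=zh_1/K$ and $E(z)=\vartheta z/K$. Then \eqref{Resonance} holds with no error and $E$ is $\vartheta/K$-separated. Proposition~\ref{PropMain}(a) applies with $\Lambda\ge R^{1/2-C\varepsilon}$, and we conclude by \eqref{Criterion}. \hfill$\Box$

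\subsection*{Proof of (ii)}
Now $N\le n$, so $\dim Z<n(m+1)$ and there is a real point $\mathbf h\notin Z$. The set $V$ in \eqref{Stable} contains all the polynomials $\theta\cdot y+q(y)$ with $\theta\in Q$, for some $q$ with rational coefficients and some cube $Q\subset\R^m$. Neither $q$ nor $Q$ depends on $R$.

Let $K=\lfloor R^{(1-\varepsilon)/(m+k)}\rfloor$ and choose $\theta\in Q$ by Lemma~\ref{LemDrift}, so that $E_\theta$ is $cR^{-1+\varepsilon}$-separated on $pA_K$. By \eqref{Stable} there are bounded $h_0,\dots,h_m$ with
\[
P_R(h_0+y_1h_1+\dots+y_mh_m)=P_R(h_0)+\theta\cdot y+q(y).
\]
Hence \eqref{Resonance} holds with no error for $A=A_K$, $E=E_\theta$, $\xi_*=h_0$ and $L(z,j)=K^{-1}\sum_iz_ih_i$. Proposition~\ref{PropMain}(a) applies with
\[
\Lambda=\sigma^{1+n/2}K^{m/2}\ge R^{\frac m{2(m+k)}-C\varepsilon},
\]
and \eqref{Criterion} gives the result. \hfill$\Box$

\subsection*{Proof of (iii)}
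Here $P_R=P$. Let $r=\lceil k/2\rceil$ and consider the map
\[
\Psi:(u,v)\in\R^r\times\R^r\longmapsto\sum_{l=1}^r(u_l+yv_l)^k,
\]
with values in the polynomials of degree at most $k$ in one variable $y$, modulo constants. Its differential is onto when $v=(1,\dots,1)$ and the $u_l$ are distinct. Indeed, its range contains $(y+u_l)^k$ and $(y+u_l)^{k-1}$ for every $l$. If a functional $\lambda$ annihilates these and the constants, then $x\mapsto\lambda((y+x)^k)$ is a polynomial of degree at most $k-1$ with $r$ double zeros. It therefore vanishes identically, and so $\lambda=0$. Consequently there are a rational polynomial $q_0$ and an interval $J$ such that $\vartheta y+q_0(y)$ lies in the image under $\Psi$ of a fixed bounded set for all $\vartheta\in J$.

Let $q(y)=q_0(y_1)+\dots+q_0(y_m)$ and $K=\lfloor R^{(1/2-\varepsilon)/(m+k)}\rfloor$. Choose $\theta\in J^m$ by Lemma~\ref{LemDrift}, and bounded $(u^i,v^i)$ with $\Psi(u^i,v^i)=\theta_iy+q_0(y)$. Since $1+mr\le n$, we may define
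\[
\xi(y)=(1,\,u^1+y_1v^1,\,\dots,\,u^m+y_mv^m,\,0,\dots,0)\in\R^n .
\]
Then $P(\xi(y))=P(\xi(0))+\theta\cdot y+q(y)$ up to a constant, and $\partial_1P(\xi(y))=k$. The frequencies $\xi(z/K)$ thus satisfy \eqref{Resonance} and \eqref{Speed} with no error, for $A=A_K$, $E=E_\theta$, $w=(1,0,\dots,0)$ and $b=k$. As $E_\theta$ is $cR^{-1/2+\varepsilon}$-separated on $pA_K$, Proposition~\ref{PropMain}(b) applies with
\[
\Lambda\ge R^{\frac14+\frac m{4(m+k)}-C\varepsilon}=R^{\frac12-\frac k{4(m+k)}-C\varepsilon},
\]
and \eqref{Criterion} finishes the proof. \hfill$\Box$

\section{Proof of Theorem \ref{ThmFrac}}\label{SecFrac}

Fix $\xi_0\ne0$ at which $H=D^2P_\infty(\xi_0)$ is invertible, and let $B$ be a small ball centered at $\xi_0$. The vector $v=\nabla P_\infty(\xi_0)$ is nonzero, because $H\xi_0=(a-1)v$ by Euler's identity. Let $v_R$ and $H_R$ be the gradient and the Hessian of $P_R$ at $\xi_0$, so that $v_R\to v$ and $H_R\to H$. Uniformly for small $h$ and large $R$,
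\begin{equation}\label{Taylor}
\begin{split}
P_R(\xi_0+h)&=P_R(\xi_0)+v_R\cdot h+\tfrac12\,h\cdot H_Rh+O(|h|^3),\\
\nabla P_R(\xi_0+h)&=v_R+H_Rh+O(|h|^2).
\end{split}
\end{equation}

We first dispose of the case where $H$ is indefinite. Its null cone spans $\R^n$, so it contains a vector that is not orthogonal to $v$. This vector is a regular zero of the quadratic form, so for large $R$ there is a unit vector $h$ with $h\cdot H_Rh=0$ and $|v_R\cdot h|\gtrsim1$. Take $\mu=R^{-1/3-\varepsilon}$, $K=\lfloor R^{2/3-2\varepsilon}\rfloor$, $A=\{1,\dots,K\}$, $\xi_*=\xi_0$, $L(z)=\mu zh/K$ and $E(z)=v_R\cdot L(z)$. The error in \eqref{Resonance} is $O(\mu^3)=o(\sigma/R)$, and $E$ is $cR^{-1+\varepsilon}$-separated. By Proposition~\ref{PropMain}(a) and \eqref{Criterion}, convergence fails for every $s<1/3$, which implies (i)--(iii).

From now on $H$ is definite. For the proofs of (i)--(iii) we set $m=n-1$. Since $n\ge2$, we can fix a unit vector $w$ such that $v\cdot w\ne0$ and $Hw$ is not parallel to $v$. Choose a linear isomorphism
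\[
J:\R^m\to(H_Rw)^\perp\qquad\text{such that}\qquad Jy\cdot H_RJy=\pm|y|^2 .
\]
Both $J$ and its inverse are bounded uniformly in $R$. The vector $\theta=J^Tv_R$ satisfies $|\theta|\simeq1$, because $v$ is not parallel to $Hw$. Composing $J$ with an orthogonal map, we can give $\theta$ any direction we wish. For $|y|\lesssim1$ and small $\mu$, \eqref{Taylor} becomes
\begin{equation}\label{Reduced}
\begin{split}
P_R(\xi_0+\mu Jy)&=P_R(\xi_0)+\mu\,\theta\cdot y\pm\tfrac12\mu^2|y|^2+O(\mu^3),\\
\partial_wP_R(\xi_0+\mu Jy)&=v_R\cdot w+O(\mu^2).
\end{split}
\end{equation}
We will always have $\mu\le R^{-1/3}$, so \eqref{Speed} holds with $b=v_R\cdot w$, and $|b|\ge 1/C_0$ after enlarging $C_0$. Moreover, if $A\subset G=\R^m$ lies on a sphere of radius $O(1)$ centered at the origin, the quadratic term in \eqref{Reduced} is constant on $A$. Therefore \eqref{Resonance} holds for large $R$ with
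\begin{equation}\label{OnSphere}
\xi_*=\xi_0,\qquad L(y)=\mu Jy,\qquad E(y)=\mu\,\theta\cdot y,\qquad\text{provided }\mu^3=o(\sigma/R).
\end{equation}

\subsection*{Proof of (iii)}
Let $\mu=R^{-1/3-\varepsilon}$ and $K=\lfloor R^{(1/6-2\varepsilon)/m}\rfloor$. The function $|y|^2$ takes at most $mK^2$ values on $K^{-1}\{1,\dots,K\}^m$, so it is constant on a subset $A$ with $\#A\ge K^{m-2}/m$. Clearly $\#pA\le(pK)^m$. The set $Z=(pA-pA)\setminus\{0\}$ satisfies
\[
\sum_{z\in Z}|z|^{-1}\le K\sum_{\ell\in\Z^m,\ 0<|\ell|_\infty\le pK}|\ell|^{-1}\lesssim_pK^m .
\]
Give $\theta$ the direction provided by Lemma~\ref{LemDirection}. Then the map $E$ in \eqref{OnSphere} is $\delta$-separated on $pA$ with $\delta\gtrsim_p\mu K^{-m}\ge R^{-1/2+\varepsilon}$. Proposition~\ref{PropMain}(b) applies with
\[
\Lambda\ge R^{\frac14+\frac{m-2}{12m}-C\varepsilon}=R^{\frac13-\frac1{6(n-1)}-C\varepsilon},
\]
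and we conclude by \eqref{Criterion}. \hfill$\Box$

\subsection*{Proof of (ii)}
Now $m=2$, and the set above may have only a bounded number of points. We use instead the following lemma, which is proved in Section~\ref{SecCircle}.

\begin{lemma}\label{LemCircle}
There is $p\in\N$ such that, for arbitrarily large $M$, the unit circle contains a set $A$ with $\#A=M$ and $\#pA\le M^{p/5}$, and distinct points of $pA$ are at distance at least $M^{-p/10}$.
\end{lemma}

In place of \eqref{Default}, take this $p$ and
\[
\sigma=M^{-1/10},\qquad R=M^{10p},\qquad\mu=R^{-2/5}.
\]
Then $\sigma\le(\#pA)^{-1/(2p)}$ and $\mu^3=o(\sigma/R)$. For $Z=(pA-pA)\setminus\{0\}$ we have
\[
\sum_{z\in Z}|z|^{-1}\le M^{2p/5}M^{p/10}=R^{1/20}.
\]
By Lemma~\ref{LemDirection} we can direct $\theta$ so that the map $E$ in \eqref{OnSphere} is $cR^{-9/20}$-separated on $pA$. Proposition~\ref{PropMain}(b) applies with
\[
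\Lambda=R^{1/4}\sigma^{5/2}M^{1/2}=R^{1/4}M^{1/4}=R^{\frac14+\frac1{40p}} .
\]
By \eqref{Criterion}, this proves (ii) with $\varepsilon_0=1/(40p)$. \hfill$\Box$

\subsection*{Proof of (i)}
By (ii) and (iii) we may assume that $n=2$, so $m=1$ and $\theta$ is a real number. Fix $K\in\N$ and numbers $y_1,\dots,y_K\in[0,1]$ that are linearly independent over $\Q$. Let $A=\{e_1,\dots,e_K\}$ be the standard basis of $G=\Z^K$. Since $\#pA\le(p+1)^K$, we can choose $p=p(K)$ so that $\sigma=1/2$ is allowed. With $\mu=R^{-2/5}$ and $\xi_*=\xi_0$, define the homomorphisms by
\[
L(e_j)=\mu Jy_j,\qquad E(e_j)=P_R(\xi_0+\mu Jy_j)-P_R(\xi_0).
\]
Then \eqref{Resonance} holds with no error. For $z$ in the finite set $(pA-pA)\setminus\{0\}$, \eqref{Reduced} gives
\[
|E(z)|=\Big|\mu\,\theta\sum_jz_jy_j+O_K(\mu^2)\Big|\gtrsim_K R^{-2/5}
\]
for large $R$. Hence Proposition~\ref{PropMain}(b) applies once $R$ is large in terms of $K$, and $\Lambda=\frac14R^{1/4}K^{1/2}$. The constants in \eqref{LowerBound} do not depend on $K$ or $p$. Letting $K\to\infty$ in \eqref{Criterion}, we see that convergence fails in $H^{1/4}$. \hfill$\Box$

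\subsection*{Proof of (iv)}
When $1<a<2$ we can use a paraboloid in place of the sphere, and so the full Dirichlet kernel. Now let $m=n-2$, $\xi_0=(1,0,\dots,0)$ and $\gamma=\sqrt{2-a}/a$. Consider the frequencies
\begin{equation}\label{Paraboloid}
\xi=(1,\gamma\tau,\eta)\in\R\times\R\times\R^m,\qquad\tau=\frac a2|\eta|^2 .
\end{equation}
For small $\tau$ they satisfy
\[
|\xi|^2=1+\frac2a\tau+\frac{2-a}{a^2}\tau^2=(1+\tau)^{2/a}+O(\tau^3),
\]
so that $P(\xi)=1+\tau+O(\tau^3)$. Let $w=(w_1,w_2,0)$ be the unit vector with $w_1>0$ and $\gamma w_2=(\frac2a-1)w_1$. Then
\[
\partial_wP(\xi)=a|\xi|^{a-2}\,w\cdot\xi
=aw_1\Big(1-\big(\tfrac2a-1\big)\tau+O(\tau^2)\Big)\Big(1+\big(\tfrac2a-1\big)\tau\Big)
=aw_1+O(\tau^2).
\]

Let $\mu=R^{-1/3-\varepsilon}$ and $K=\lfloor R^{(1/6-2\varepsilon)/(m+2)}\rfloor$. Use \eqref{DefAK} with $q(y)=|y|^2$, $k=2$ and $\nu=1$, and choose $\theta\in[0,1]^m$ by Lemma~\ref{LemDrift}. To the point $\kappa=(z,|z|^2)\in A_K$ we assign the frequency \eqref{Paraboloid} with
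\[
\eta=\sqrt{2\mu/a}\,\Big(\frac zK+\frac\theta2\Big),\qquad\text{so that}\qquad\tau=\frac{\mu|\theta|^2}4+\mu E_\theta(\kappa).
\]
Both $\eta$ and $\tau$ are affine functions of $\kappa$, so these frequencies have the form $\xi_*+L(\kappa)$. Since $P_R=P$ and $\tau=O(\mu)$, conditions \eqref{Resonance} and \eqref{Speed} hold with $E=\mu E_\theta$ and $b=aw_1$. Moreover, $E$ is $\delta$-separated on $pA_K$ with $\delta\gtrsim\mu K^{-m-2}\ge R^{-1/2+\varepsilon}$. Proposition~\ref{PropMain}(b) applies with
\[
\Lambda\ge R^{\frac14+\frac m{12(m+2)}-C\varepsilon}=R^{\frac13-\frac1{6n}-C\varepsilon},
\]
and \eqref{Criterion} completes the proof. \hfill$\Box$

\section{Points on the circle}\label{SecCircle}

It remains to prove Lemma~\ref{LemCircle}. The construction of the set $A$ is that of \cite{OpenAI,Remarks}. We reproduce it in order to check the two properties of $pA$. The only input is the following known fact.

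\begin{theorem}[Golod--Shafarevich towers, see \cite{HM,TV}]\label{ThmTower}
There are a constant $C$ and totally real number fields $F$ of arbitrarily large degree $d$, with discriminant at most $C^d$, in which the prime $5$ splits completely.
\end{theorem}

Such fields are obtained from a real quadratic field in which $5$ splits and sufficiently many primes ramify. Its maximal unramified pro-$2$ extension in which the real places and the primes above $5$ split completely is infinite.

\begin{proof}[Proof of Lemma~\ref{LemCircle}]
Let $F$ be as in Theorem~\ref{ThmTower} and let $\mathbb K=F(i)$. This field has degree $2d$, and its discriminant satisfies $|\Delta|\le4^dC^{2d}$. Denote by a bar the nontrivial automorphism of $\mathbb K$ over $F$, which corresponds to complex conjugation under every embedding into $\C$. Choose one embedding $\iota_1,\dots,\iota_d$ from each conjugate pair.

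By Minkowski's bound, every ideal class contains an integral ideal of norm at most $|\Delta|^{1/2}$. The class number is therefore at most $|\Delta|\,\zeta_{\mathbb K}(2)\le|\Delta|\,\zeta(2)^{2d}\le C_1^d$. Fix an integer $l\ge2C_1$. The prime $5$ splits completely in $F$ and in $\Q(i)$, hence in $\mathbb K$, so
\[
5\mathcal O_{\mathbb K}=\prod_{j=1}^d\mathfrak p_j\overline{\mathfrak p}_j
\]
with $2d$ distinct prime ideals. Among the $(l+1)^d$ ideals
\[
I=\prod_{j=1}^d\mathfrak p_j^{\,l_j}\,\overline{\mathfrak p}_j^{\,l-l_j},\qquad0\le l_j\le l,
\]
we can thus select $M=2^d$ that lie in a single class. Let $I_0$ be one of them. For each selected $I$ write $II_0^{-1}=(\alpha_I)$, and set $u_I=\alpha_I/\overline\alpha_I$. Then $|\iota_j(u_I)|=1$ for all $j$. Since $I\overline I=I_0\overline I_0=(5^l)$, we have $(u_I)=(II_0^{-1})^2$. Hence the $u_I$ are distinct and $5^{2l}u_I\in\mathcal O_{\mathbb K}$. Let $A=\{\iota_1(u_I)\}$, a set of $M$ points of the unit circle.

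Choose $p$ so large that $T=5^{2l}p$ satisfies $(2T+1)^2\le2^{p/5}$. This choice does not depend on $d$. Every point of $pA$ is $5^{-2l}\iota_1(\beta)$ for some $\beta\in\mathcal O_{\mathbb K}$ with $|\iota_j(\beta)|\le T$ for all $j$. If $\beta\ne\beta'$ are two such integers, the norm of their difference is a nonzero integer, so
\begin{equation}\label{Norm}
\prod_{j=1}^d|\iota_j(\beta-\beta')|\ge1 .
\end{equation}
In particular, the open polydiscs of radius $1/2$ centered at the points $(\iota_j(\beta))_j\in\C^d$ are disjoint. Comparing volumes,
\[
\#pA\le(2T+1)^{2d}\le M^{p/5}.
\]
By \eqref{Norm} again, distinct points of $pA$ are at distance at least
\[
5^{-2l}(2T)^{-(d-1)}\ge(2T)^{-d}\ge M^{-p/10}. \qedhere
\]
\end{proof}

\appendix

\section{}\label{App}

We justify \eqref{Criterion} by the usual superposition of counterexamples at widely separated scales.

\begin{lemma}\label{LemGlue}
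Let $s\ge0$, $c>0$, $\tau_j\to0$ and $M_j\to\infty$. Assume that there are functions $f_j$, with $\|f_j\|_{H^s}\le1$ and $\widehat f_j\in L^1$, such that
\[
\Big|\Big\{x\in B(0,1):\sup_{0<t\le\tau_j}|e^{itP(D)}f_j(x)|>M_j\Big\}\Big|\ge c .
\]
Then convergence fails in $H^s$.
\end{lemma}

\begin{proof}
Each $e^{itP(D)}f_j(x)$ is continuous in $(x,t)$. Hence there is a finite set $T_j\subset(0,\tau_j]$ such that
\[
X_j=\Big\{x\in B(0,1):\max_{t\in T_j}|e^{itP(D)}f_j(x)|>M_j\Big\}
\]
has measure at least $c/2$. Let $g_j=M_j^{-1/2}f_j$. Passing to a subsequence, we may assume that
\[
M_j^{1/2}\ge2^j\Big(1+\sum_{l<j}\#T_l\Big)+2\sum_{l<j}\|\widehat g_l\|_1 .
\]
Then $f=\sum_jg_j$ belongs to $H^s$. Since the flow is unitary on $L^2$, the function
\[
W(x)=\sum_j\sum_{t\in T_j}\sum_{l>j}|e^{itP(D)}g_l(x)|
\]
satisfies $\|W\|_2\lesssim\sum_l2^{-l}$. Thus, for almost every $x$, we have $W(x)<\infty$ and $e^{itP(D)}f(x)=\sum_le^{itP(D)}g_l(x)$ for all $t\in\bigcup_jT_j$. If such an $x$ belongs to $X_j$, then
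\[
\max_{t\in T_j}|e^{itP(D)}f(x)|\ge M_j^{1/2}-\sum_{l<j}\|\widehat g_l\|_1-W(x)\ge\tfrac12M_j^{1/2}-W(x).
\]
The points that belong to infinitely many $X_j$ form a set of measure at least $c/2$. Since $\bigcup_jT_j$ can be listed as a sequence tending to zero, the lemma follows.
\end{proof}

\end{document}
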